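\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lb}{\underline L}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[]{Topology forces singularity formation in the higher dimensional Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in every dimension $d\geq4$, a smooth, decaying, co-rotational Skyrme field either blows up in finite time or scatters to the vacuum. No bound on the size of the solution is assumed. In particular, all fields of nonzero degree blow up in finite time, and for localized data the lifespan is bounded in terms of the energy and the support. In the energy critical dimension $d=4$ we also describe every singularity: continuously in time, the solution resolves into a tower of Yang--Mills instantons with alternating signs.
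\end{abstract}
\maketitle

\section{Introduction}
A Skyrme field is a map $\Psi:\R^{1+d}\to\mathbb S^d$ which is critical for the action
\[
\int_{\R^{1+d}}\Big(\frac12\operatorname{tr}\mathsf g+\frac14\big((\operatorname{tr}\mathsf g)^2-\operatorname{tr}\mathsf g^2\big)\Big)\,dt\,dx,\qquad \mathsf g_{\mu\nu}=\partial_\mu\Psi\cdot\partial_\nu\Psi .
\]
Traces are taken with the Minkowski metric, and the two coupling constants have been removed by scaling. The field is \emph{co-rotational} if $\Psi=(\frac xr\sin\psi,\cos\psi)$ with $\psi=\psi(t,r)$ and $r=|x|$. The angle $\psi$ then solves
\begin{equation}\label{skyrme}
\begin{split}
\Big(1+\frac{(d-1)\sin^2\psi}{r^2}\Big)&(\psi_{tt}-\psi_{rr})-\frac{d-1}r\Big(1+\frac{(d-3)\sin^2\psi}{r^2}\Big)\psi_r\\
&+\frac{(d-1)\sin2\psi}{2r^2}\Big(1+\psi_t^2-\psi_r^2+\frac{(d-2)\sin^2\psi}{r^2}\Big)=0
\end{split}
\end{equation}
and conserves the energy $E=E_2+E_4$, where
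\begin{align*}
E_2&=\frac12\int_0^\infty\Big(\psi_t^2+\psi_r^2+\frac{(d-1)\sin^2\psi}{r^2}\Big)r^{d-1}dr,\\
E_4&=\frac{d-1}2\int_0^\infty\sin^2\psi\,\Big(\psi_t^2+\psi_r^2+\frac{(d-2)\sin^2\psi}{2r^2}\Big)r^{d-3}dr .
\end{align*}
Using the symmetries $\psi\mapsto\pm(\psi-l\pi)$, $l\in\Z$, we normalize $\psi(t,\infty)=0$. Then $\psi(t,0)=k\pi$, and we call $k\in\Z$ the degree.

Skyrme \cite{S61} designed the quartic term to keep fields of nonzero degree from collapsing. In dimension three it does so: co-rotational solutions are global \cite{L21,GG18} and scatter to a soliton \cite{J26}. In dimension five, McNulty \cite{M24} found an open set of data which blow up, and he left open whether singularities already form in dimension four. We show that they do, and that the transition between $d=3$ and $d=4$ is complete. For $d\geq4$, no field of nonzero degree exists for all positive times.

\subsection{The strong field limit}
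At small scales $E_4$ dominates $E_2$. Set $z_0(\psi)=\int_0^\psi|\sin y|\,dy$ and define $S$ by $S(z_0(\psi))=\sin^2\psi$. Thus $S$ is the $2$-periodic extension of $z(2-z)$ from $[0,2]$. Let
\[
f_0(z)=S(z)S'(z)=4z-6\int_0^zS .
\]
In the variable $z=z_0(\psi)$, the equation belonging to $E_4$ alone is
\begin{equation}\label{strong}
z_{tt}-z_{rr}-\frac{d-3}rz_r+\frac{d-2}2\,\frac{f_0(z)}{r^2}=0 .
\end{equation}
For $0\leq z\leq2$ this is the equivariant Yang--Mills equation for $1-z$; see \cite{J26} for the history of this observation. Large solutions leave that range, and $f_0$ is only $C^{1,1}$ on $\R$.

When $d=4$, a static solution of \eqref{strong} with finite energy satisfies $r^2z_r^2=S(z)^2$. It is therefore either an even integer $2l$, or $2l\pm Q_\la$, where
\[
Q_\la(r)=Q(r/\la),\qquad Q(r)=\frac2{1+r^2}=z_0\big(2\arctan(1/r)\big).
\]
This is the instanton, and it has $E_4=4$.

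\subsection{The main results}
We call $(\psi_0,\psi_1)$ \emph{admissible data of degree $k$} if $\psi_0-k\pi$ and $\psi_1$ are restrictions of smooth odd functions, $\psi_0(\infty)=0$, and
\[
\partial_r^{j+1}\psi_0,\ \partial_r^j\psi_1\in L^2\big((1,\infty),r^{d-1}dr\big)\quad\text{for all }j\geq0 .
\]
Such data have finite energy and generate a smooth \emph{admissible solution} on a maximal interval $[0,T_+)$. If $T_+<\infty$, the solution extends smoothly to $t=T_+$ for $r>0$, and $\psi_r$ is unbounded near $(T_+,0)$; see Section \ref{sec:reform}.

\begin{theorem}\label{main}
Let $d\geq4$ and let $\psi$ be an admissible solution of degree $k$.
\begin{enumerate}
\item If $k\neq0$, then $T_+<\infty$. If in addition the energy is at most $E$ and the data vanish for $r\geq R$, then $T_+\leq T_*$, where $T_*$ depends only on $d$, $E$ and $R$.
\item If $T_+=\infty$, then $k=0$ and $\psi$ scatters. That is, there is a finite energy solution of $\phi_{tt}-\phi_{rr}-\frac{d-1}r\phi_r+\frac{d-1}{r^2}\phi=0$ such that
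\[
\lim_{t\to\infty}\int_0^\infty\Big(|\partial_{t,r}(\psi-\phi)|^2+\frac{|\psi-\phi|^2}{r^2}\Big)r^{d-1}dr=0 .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{resolution}
Let $d=4$ and let $\psi$ be an admissible solution with energy $E$ and $T=T_+<\infty$. There are $N\geq1$, signs $\iota_1,\dots,\iota_N$, and smooth positive functions $\la_N\ll\dots\ll\la_1\ll T-t$ such that
\[
\psi(t,r)=\psi(T,r)+\sum_{j=1}^N2\iota_j\arctan\frac{\la_j(t)}r+o(1)\quad\text{as }t\uparrow T,
\]
uniformly in $r>0$. The energy $E^*$ of $(\psi,\psi_t)(T)$ equals $E-4N$. The decomposition also holds in the energy norm: with $z=\int_0^\psi(r^2/3+\sin^2y)^{1/2}dy$ and $g=z(t)-z(T)-\sum_j\iota_jQ_{\la_j(t)}$,
\begin{equation}\label{norm}
\lim_{t\uparrow T}\int_0^\infty\Big(|z_t(t)-z_t(T)|^2+g_r^2+\frac{g^2}{r^2}\Big)r\,dr=0 .
\end{equation}
Finally, for $2\leq j\leq N$ we have $\iota_j=-\iota_{j-1}$ and $\la_j=O(\la_{j-1}^A)$ for every $A$.
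\end{theorem}

\begin{remark}[Collapse of charge]
Since the signs alternate, $\psi(T,0^+)$ differs from $k\pi$ by $0$ or $\pm\pi$. In dimension four, the first singularity destroys at most one unit of topological charge.
\end{remark}

\begin{remark}[Late blowup and degree zero]
If $(\psi_0,\psi_1)=(k\pi,0)$ on $[0,R]$ with $k\ne0$, then $R\leq T_+<\infty$. So arbitrarily large blowup times occur. By finite speed of propagation, changing blowup data far from the origin gives blowup in degree zero as well.
\end{remark}

\begin{remark}[What is not proved]
We do not identify the blowup profile for $d\geq5$. For $d=4$ we do not determine the rate of $\la_1$, nor whether $N\geq2$ occurs.
\end{remark}

\subsubsection{Reformulation as a semilinear wave equation}\label{sec:reform}
We use a version of the change of variables of Li \cite{L21}; see also \cite{J26}. Put $p=\frac{d-3}2$ and
\begin{gather*}
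h(r,y)=r^p\big(r^2+(d-1)\sin^2y\big)^{1/2},\qquad\theta(r,y)=\frac{(d-1)\sin^2y}{r^2+(d-1)\sin^2y},\\
V(r,y)=\tfrac{d-1}2r^{d-3}\sin^2y+\tfrac{(d-1)(d-2)}4r^{d-5}\sin^4y .
\end{gather*}
The Lagrangian of \eqref{skyrme} is $\frac12h^2(\psi_t^2-\psi_r^2)-V$. Hence $Y=\int_0^\psi h(r,y)\,dy$ solves
\begin{equation}\label{Yeq}
Y_{tt}-Y_{rr}+F(r,Y)=0,\qquad F=\frac{V_y}h(r,\psi)+\int_0^\psi h_{rr}\,dy .
\end{equation}
We have $rh_r=(\frac{d-1}2-\theta)h$, $r\theta_r=-2\theta(1-\theta)$, $h_y=\theta h\cot y$, $\theta_y=2\theta(1-\theta)\cot y$, and $r^2V_y=(d-1-\theta)h^2\sin y\cos y$. These identities give
\begin{align*}
r^2h_{rr}/h&=\tfrac14(d-1)(d-3)-(d-4)\theta-\theta^2,\\
r^2(V_y/h)_y/h&=\big(d-1+(d-4)\theta+\theta^2\big)\cos^2y-(d-1-\theta)\sin^2y .
\end{align*}
Adding them, we find
\begin{equation}\label{FY}
r^2F_Y=c_d-q(\theta)\sin^2\psi,\qquad c_d=\frac{d^2-1}4,\qquad q(\theta)=2(d-1)+(d-5)\theta+\theta^2 .
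\end{equation}
In particular $|F_Y|\lesssim r^{-2}$ at all amplitudes, and $F(r,0)=0$. We write $W(r,Y)=\int_0^YF$.

Now let $a(r,y)=\sin(ry)/r$ and $\zeta=r^{-(d+1)/2}Y=\int_0^{\psi/r}(1+(d-1)a^2)^{1/2}dy$. Then
\begin{equation}\label{zeta}
\zeta_{tt}-\zeta_{rr}-\frac{d+1}r\zeta_r=\mathcal G(r,\zeta):=\int_0^{\psi/r}a^2\,q\big(\theta(r,ry)\big)\big(1+(d-1)a^2\big)^{1/2}dy .
\end{equation}
Since $\mathcal G$ is smooth and even in $r$, this is a smooth semilinear wave equation on $\R^{1+(d+2)}$. It has finite speed of propagation, and its solutions stay smooth as long as they stay bounded \cite{So}. We apply it to $\psi-k\pi$ near the origin, and use the globally Lipschitz equation \eqref{Yeq} away from the origin. This gives the local theory stated before Theorem \ref{main}.

Let $L=\partial_t+\partial_r$ and $\Lb=\partial_t-\partial_r$. A sequence of smooth solutions $\psi_n$ on $(-T_n,T_n)\times[0,\infty)$, $T_n\to\infty$, is called \emph{quiet} if the following hold with constants independent of $n$.
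\begin{itemize}
\item[(Q1)] The energies are bounded and $\psi_n(t,\infty)=0$.
\item[(Q2)] $|L^jY_n|\leq C_{j,\delta}$ for $r\geq\delta$, for all $j\geq1$ and $\delta>0$.
\item[(Q3)] $|LY_n|\leq\mathcal R_n^-(t+r)+Cr^{-1/2}$ and $|\Lb Y_n|\leq\mathcal R_n^+(t-r)+Cr^{-1/2}$, where $\mathcal R_n^\pm\to0$ in $L^2_{\rm loc}(\R)$.
\end{itemize}
Time translates of a global solution are quiet, and Theorem \ref{main} will be deduced from the next result.

\begin{theorem}\label{quiet}
Let $d\geq4$ and let $(\psi_n)$ be quiet. Then $\psi_n(0,\cdot)\to0$ uniformly, and for large $n$ we have $|\psi_n(0,r)|\leq r^{1/2}$ on $[0,1]$.
\end{theorem}

\subsection{Discussion of related results}
\subsubsection{The Skyrme model}
Large co-rotational data are globally regular for $d=2$ by Creek \cite{C13}, and for $d=3$ by Li \cite{L21} and Geba and Grillakis \cite{GG18}. Jeong \cite{J26} recently proved soliton resolution for $d=3$, confirming the numerical picture of \cite{BCR07}. For $d=5$, Chen, McNulty and Sch\"orkhuber \cite{CMS23} proved stability of an explicit self-similar solution of the strong field model, and McNulty \cite{M24} transferred this blowup to \eqref{skyrme}. Those results give a precise profile, for data close to it. For $d=4$, Speight \cite{Sp08} studied the instanton of the quartic model and noted that Derrick's argument rules it out once $E_2$ is added. We know of no earlier result on general large data for $d\geq4$.

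\subsubsection{Wave maps and Yang--Mills fields}
Bizo\'n, Chmaj and Tabor \cite{BCT00} conjectured that co-rotational wave maps $\R^{1+3}\to\mathbb S^3$ of nonzero degree always become singular. Theorem \ref{main} is the corresponding statement for the Skyrme model. Large data scattering theorems for supercritical equations, such as \cite{DKM14}, usually assume a bound on a critical norm.

For critical Yang--Mills fields, blowup was constructed in \cite{KST09,RR12}. Soliton resolution for critical radial equations was proved along a sequence of times in \cite{JK17}, and continuously in time in \cite{DKM13,CDKM1,JL21}, among other works. Alternating bubble towers for wave maps are constructed in \cite{KP26,HK26}. None of these results applies directly to \eqref{skyrme}.

\subsection{Outline of the proof}
By \eqref{FY}, integration along null rays controls $LY$ pointwise, and controls $\Lb Y$ up to a radiation field in $L^2$. Limits of a quiet sequence therefore emit and receive no radiation. In Section \ref{sec:liouville} we show that such limits are static. Reducing the dynamics to the rigidity of non-radiative solutions is the strategy of Duyckaerts, Kenig and Merle \cite{DKM13}. We carry it out with a positive Volterra operator in place of channel of energy estimates. For $d=4$ there is a resonance, which we exclude through the sign of the quadratic nonlinearity. That mechanism is due to Collot, Duyckaerts, Kenig and Merle \cite{CDKM2}.

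The main task is then to exclude concentration at the origin. For $d=4$, rigidity shows that the solution is a tower of instantons. In Section \ref{sec:four} we treat them one at a time, from the inside out. The scale $\la$ of an instanton inside one of scale $\La$ obeys, in an integrated sense,
\[
\la''\approx\pm12\la/\La^2-\la\log(1/\la).
\]
The first term is the known interaction of two bubbles, compare \cite{JL18}, and the second comes from $E_2$. Each inner instanton either collapses or is negligible. The outermost one then feels only the second term, and collapses in bounded time.

In Section \ref{sec:origin} we treat $d\geq5$, and $d=4$ once the instantons are gone. We choose times at which the size of the nonlinear core is almost constant, rescale, and reach a contradiction with a Liouville theorem. Throughout, weighted estimates are proved by rescaling and compactness, in the spirit of Simon \cite{Si97} and of Pol\'a\v cik, Quittner and Souplet \cite{PQS07}.

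\subsection{Notation and conventions}
We write $x\lesssim y$ for $x\leq Cy$, and $x\simeq y$ if also $y\lesssim x$. Constants do not depend on the sequence index, and we pass to subsequences without relabeling. We write $\partial=(\partial_t,\partial_r)$. Limit equations hold in the sense of distributions on $r>0$. The \emph{outward cone} of $(t,r)$ is $\{(t',r'):r'-r\geq|t'-t|\}$.

\section{Characteristic formulation}
Since $L\Lb Y=-F$, for $s\geq0$ we have
\begin{equation}\label{transport}
\begin{split}
LY(t,r)&=LY(t-s,r+s)-\int_0^sF|_{(t-s',r+s')}\,ds',\\
\Lb Y(t,r)&=\Lb Y(t+s,r+s)+\int_0^sF|_{(t+s',r+s')}\,ds' .
\end{split}
\end{equation}

\begin{lemma}\label{energybound}
If the energy is at most $E$ and $\psi(t,\infty)=0$, then $|\psi|\lesssim r^{1-d/2}$, $|Y|\lesssim r^{1/2}$ and $|F|\lesssim r^{-3/2}$. If $d=4$, then also $|\psi|\lesssim1$. The constants depend only on $d$ and $E$.
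\end{lemma}
\begin{proof}
The first bound follows from $E_2$ and the Cauchy--Schwarz inequality. For $d\geq5$ we get in the same way $|z_0(\psi)|\lesssim r^{2-d/2}$ from $E_4$. For $d=4$ we have $\int|\sin\psi|^3|\psi_r|\,dr\lesssim E_4$, so $\psi$ and $z_0(\psi)$ are bounded. Now use $|Y|\lesssim r^{p+1}|\psi|+r^p|z_0(\psi)|$ and \eqref{FY}.
\end{proof}

\begin{lemma}\label{getquiet}
\leavevmode
\begin{enumerate}
\item An admissible solution satisfies $|L^jY|\leq C_{j,\delta}$ for $j\geq1$, $r\geq\delta$ and $0\leq t<T_+$.
\item If $T_+=\infty$ and $s_n\to\infty$, then $\psi(s_n+\cdot)$ is quiet.
\item Let $\psi_n$ be admissible solutions with bounded energy and $T_+\to\infty$, whose data vanish for $r\geq R$. Then suitable time translates of the $\psi_n$ are quiet.
\end{enumerate}
\end{lemma}
\begin{proof}
With $X=r^{p+1}\psi$ we have $Y=\int_0^X(1+(d-1)r^{-2}\sin^2(r^{-p-1}x))^{1/2}dx$. On the set $r\geq\delta$, $|Y|\lesssim r^{1/2}$, all derivatives of positive order of $(r,X)\mapsto Y$ and of $(r,Y)\mapsto X$ are bounded. By \eqref{FY}, all derivatives of $F$ are $O(r^{-3/2})$ there. By admissibility and the equation, each $L^jY(0,\cdot)$, $j\geq1$, is bounded for $r\geq\delta$. Integrating $\Lb L^{j+1}Y=-L^j[F(r,Y)]$ along the rays $t+r=\mathrm{const}$ proves (1) by induction on $j$. In the situation of (3), the resulting constants on $t+r\geq R$ depend only on $d,E,j,\delta$.

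By Hardy's inequality, $\partial Y(t)$ is bounded in $L^2(1,\infty)$ in terms of the energy. For (2), use \eqref{transport} with $\mathcal R^-(v)=|LY(0,v)|$ and $\mathcal R^+(u)=\lim_{t\to\infty}|\Lb Y(t,t-u)|$. The first function is in $L^2(1,\infty)$, and the second is in $L^2(\R)$ by Fatou's lemma. Their translates tend to zero in $L^2_{\rm loc}$.

For (3), take $T<T_+$ with $T\to\infty$. We can take $\mathcal R^-(v)=0$ for $v\geq R$, and $\mathcal R^+(u)=|\Lb Y(T,T-u)|$ for $u<T-1$. Some interval of length $\sqrt T$ in $[T/3,2T/3]$ carries only $O(T^{-1/2})$ of $\int|\mathcal R^+|^2$. Translate its midpoint to $0$.
\end{proof}

We will use two elementary tools repeatedly. The second is the doubling lemma of \cite{PQS07}.

\begin{lemma}\label{compact}
Let $0<a<1$. Suppose that on each bounded subset of $\R\times(0,\infty)$, for large $n$, the functions $\phi_n$, $L\phi_n$, $\Lb L\phi_n$ are continuous and $|\phi_n|+r|L\phi_n|+r^2|\Lb L\phi_n|\lesssim r^a$. Then a subsequence of $\phi_n$ converges locally uniformly.
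\end{lemma}
\begin{proof}
In the coordinates $u=t-r$, $v=t+r$ we have $\phi_n(u,v)=\int_u^v\partial_v\phi_n(u,v')\,dv'$. For small $\delta>0$ this gives $|\phi_n(u+\delta,v)-\phi_n(u,v)|\lesssim\delta^a+\delta\int_\delta^\infty s^{a-2}ds\lesssim\delta^a$. So the sequence is locally equicontinuous.
\end{proof}

\begin{lemma}\label{doubling}
Let $M(s)>0$, and let $M$ be bounded on $I=\{|t-s|\leq7M(s)^{-1/4}\}$. Then there is $t_0$ with $K:=M(t_0)\geq M(s)$ such that the interval $\{|t-t_0|\leq K^{-1/4}\}$ lies in $I$ and $M\leq2K$ on it.
\end{lemma}
\begin{proof}
Start at $s$. Whenever the conclusion fails, move to a point of the current interval where $M$ has doubled. Since $\sum_{j\geq0}2^{-j/4}<7$, we stay in $I$, so the process stops.
\end{proof}

\section{Liouville theorems}\label{sec:liouville}
\subsection{Non-radiative solutions}
Let $\Gamma\subset\R\times(0,\infty)$ contain the outward cone of each of its points. We call a locally Lipschitz function $\phi$ on $\Gamma$ \emph{non-radiative} if $\partial\phi\to0$ uniformly as $r\to\infty$. Suppose that $\phi_{rr}-\phi_{tt}=G$ is continuous and is $O(r^{-2-a})$ as $r\to\infty$, with $a>-1$. Integration from infinity gives
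\begin{equation}\label{nonrad}
L\phi=-\int_0^\infty G(t-s,r+s)\,ds,\qquad\Lb\phi=\int_0^\infty G(t+s,r+s)\,ds,
\end{equation}
so $\partial\phi=O(r^{-1-a})$. If also $a>0$ and $\phi\to0$, then $\phi=\mathcal VG$, where $\mathcal VG(t,r)$ is half the integral of $G$ over the outward cone of $(t,r)$. The operator $\mathcal T\phi=\mathcal V(c_dr^{-2}\phi)$ is positive, and
\begin{equation}\label{eigen}
\mathcal Tr^{-a}=\frac{c_d}{a(a+1)}r^{-a},\qquad\frac{c_d}{a(a+1)}<1\iff a>\frac{d-1}2 .
\end{equation}

\begin{lemma}\label{poly}
Let $\phi$ be a non-radiative solution of $\phi_{rr}-\phi_{tt}=U\phi$ on $\Gamma$, where $U$ is continuous and $r^2U\to c_d$ uniformly as $r\to\infty$. Suppose $\phi=O(r^\alpha)$ as $r\to\infty$.
\begin{enumerate}
\item If $\alpha<-\frac{d-1}2$, then $\phi=0$.
\item If $U=c_dr^{-2}$ and $\alpha<1$, then $\partial_t^j\phi=0$ for every integer $j\geq0$ with $j>\frac{d-1}2+\alpha$.
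\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $\phi=\mathcal V(U\phi)$. By \eqref{eigen}, $\phi=0$ for large $r$. Gronwall's inequality in $r$ then gives $\phi=0$ on every outward cone. In (2), differentiating \eqref{nonrad} shows inductively that $\partial_t^j\phi$ is a non-radiative solution of size $O(r^{\alpha-j})$. Apply (1).
\end{proof}

\begin{proposition}\label{rigid1}
Let $\phi$ be a non-radiative solution of $\phi_{rr}-\phi_{tt}=\tilde F(r,\phi)$ on $\R\times(0,\infty)$ with $|\phi|\leq Cr^\alpha$, $0<\alpha<1$. Assume that $\tilde F(r,0)=0$, that $\tilde F_\phi$ is continuous, and that $r^2\tilde F_\phi(r,y)\to c_d$ as $r\to\infty$, uniformly for $|y|\leq Cr^\alpha$. Then $\phi$ is independent of $t$.
\end{proposition}
\begin{proof}
Let $a=\frac d2-1$ and $K_\eps=\sup_{t\in\R,\,r\geq1}|\phi|/(r^{-a}+\eps r^\alpha)$. Suppose that $K_\eps\to\infty$ as $\eps\to0$, and choose $(t_\eps,r_\eps)$ where the quotient is at least $K_\eps/2$. Then $r_\eps\to\infty$, and the functions $\phi(t_\eps+r_\eps t,r_\eps r)/\phi(t_\eps,r_\eps)$ are bounded by $2(r^{-a}+r^\alpha)$ for $r\geq1/r_\eps$. By \eqref{nonrad}, a subsequence converges to a nonzero, non-radiative solution of the equation with $U=c_dr^{-2}$. The limit is polynomial in $t$ by Lemma \ref{poly}, and bounded in $t$. So it is a combination of $r^{(1\pm d)/2}$, which contradicts the bound.

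Hence $\phi=O(r^{-a})$, and $\phi_t=O(r^{-d/2})$ by \eqref{nonrad}. Now apply Lemma \ref{poly}(1) to $\phi(t+s,r)-\phi(t,r)$.
\end{proof}

\begin{corollary}\label{away}
For a quiet sequence, $Y_n\to0$ locally uniformly on $\R\times(0,\infty)$.
\end{corollary}
\begin{proof}
By Lemma \ref{energybound} and (Q3), every subsequence has a further subsequence converging to a solution of \eqref{Yeq} with $|Y|+r|\partial Y|\lesssim r^{1/2}$. It is static by Proposition \ref{rigid1}, and has finite energy by lower semicontinuity. For a static solution, the derivative of $r(\frac12h^2\psi_r^2-V)$ is minus the density of $(d-2)E_2+(d-4)E_4$. This quantity tends to zero along some sequences $r\to0$ and $r\to\infty$, because the energy is finite. So $E_2=0$ and $\psi=0$.
\end{proof}

\subsection{Linear waves without incoming radiation}
\begin{lemma}\label{linear}
Let $U=(\nu^2-\frac14)r^{-2}-b(1+r^2)^{-2}$ with $\nu\geq\frac12$ and $b\in\R$. Let $\phi$ be a continuous solution of $\phi_{rr}-\phi_{tt}=U\phi$ on $\R\times(0,\infty)$. Assume that $\sup_t|\phi|$ is locally bounded and tends to $0$ as $r\to0$, and that for some $j\geq1$ we have $L^j\phi\to0$ uniformly as $r\to\infty$. Then $\phi$ is independent of $t$. If moreover $b=0$ and $\phi=o(r^{\nu+1/2})$ as $r\to\infty$, then $\phi=0$.
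\end{lemma}
\begin{proof}
Let $D=-i\partial_t$. For the first claim it suffices, by conjugation, to show that $\eta(D)\phi=0$ for $\eta\in C_c^\infty(0,\infty)$. This function satisfies the same hypotheses, and we rename it $\phi$. On bounded functions with spectrum in $\operatorname{supp}\eta$, the norm of a Fourier multiplier is controlled by a local $C^2$ norm of its symbol. In this Banach space $\phi$ solves the ordinary differential equation $\phi_{rr}=(U-D^2)\phi$.

Let $e_\pm=e^{\pm i\omega r}m_\pm(r,\omega)$ be the Jost solutions of $e''=(U-\omega^2)e$. Solve their Volterra equations along the rays $r\pm i[0,\infty)$. This shows that $m_\pm$ are holomorphic for $\operatorname{Re}r>0$, $\operatorname{Re}\omega>0$, and that $m_\pm\to1$ as $\operatorname{Re}r\to\infty$, locally uniformly in $\omega$. By Cauchy's estimates all their derivatives tend to zero. We can write $\phi=e_+(r,D)A_++e_-(r,D)A_-$ with bounded $A_\pm$. Then
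\[
L^j\phi(t,r)=\big((2iD)^jA_+\big)(t+r)+o(1)\quad\text{uniformly as }r\to\infty,
\]
so $A_+=0$.

Let $e_0(r,\omega)\sim r^{\nu+1/2}$ be the Frobenius solution at the origin. For real $\omega$ it is real, while $e_-$ and $e_+=\overline{e_-}$ are independent. So the Wronskian $\mathsf w(\omega)=e_0'e_--e_0e_-'$ does not vanish, and
\[
\mathsf w(D)A_-=e_0'(r,D)\phi-e_0(r,D)\phi_r .
\]
Average this against a smooth bump on $\delta<r<2\delta$ and integrate by parts. The result is $o(\delta^{\nu-1/2})$ as $\delta\to0$, so $A_-=0$. The last claim follows since the static solutions for $b=0$ are spanned by $r^{1/2\pm\nu}$.
\end{proof}

\subsection{The scale invariant equation in dimension four}
Here $d=4$, and $\mathfrak e=z_t^2+z_r^2+S(z)^2/r^2$. The next result imposes no boundary condition at $r=0$.

\begin{proposition}\label{rigid2}
Let $z$ be a bounded solution of \eqref{strong} on $\R\times(0,\infty)$ with $|\partial z|\lesssim1/r$ and $\sup_t\int_0^\infty\mathfrak e\,r\,dr<\infty$. Then $z$ is independent of $t$.
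\end{proposition}
\begin{proof}
Formula \eqref{nonrad} for $\sqrt r\,z$ shows that $z\in C^2$. Finite energy gives $z(t,\infty)\in2\Z$. This limit does not depend on $t$, and we take it to be $0$. By the local energy inequality, $z$ is uniformly small for $r\geq R+|t|$ when $R$ is large. Since $|z_r|\lesssim1/r$, we get $z\to0$ uniformly as $r\to\infty$ in $\Gamma=\{|t|\leq r,\ r\geq1\}$. By \eqref{nonrad}, the same holds for $r\,\partial z$.

\emph{Step 1: $|z|+r|\partial z|\lesssim r^{-3/4}$ on $\Gamma$.} In the coordinates $x=\log r$ and $\vartheta=\arcsin(t/r)$, the equation reads $\partial_x(rz_r-tz_t)=z_{\vartheta\vartheta}+f_0(z)$. Also $z_\vartheta=0$ at $\vartheta=\pm\pi/2$. Therefore
\begin{equation}\label{resonance}
A(r):=\int_{-\pi/2}^{\pi/2}(rz_r-tz_t)\cos2\vartheta\,d\vartheta\quad\text{satisfies}\quad rA'=-\int_{-\pi/2}^{\pi/2}\big(6z|z|+O(|z|^3)\big)\cos2\vartheta\,d\vartheta,
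\end{equation}
and $A(\infty)=0$. Let $\omega_\eps(r)=r^{-3/4}+\eps$, and suppose that $K_\eps=\sup_\Gamma|z|/\omega_\eps\to\infty$ as $\eps\to0$.

Take any radii $r_\eps\to\infty$. By \eqref{nonrad}, a subsequence of $z(r_\eps t,r_\eps r)/(K_\eps\omega_\eps(r_\eps))$ converges in $C^1_{\rm loc}(\{|t|\leq r,\ r>0\})$. The limit is bounded by $r^{-3/4}+1$ and solves \eqref{strong} with $f_0(z)$ replaced by $4z$. By Lemma \ref{poly} it is at most quadratic in $t$. Such solutions are spanned by six homogeneous functions, of degrees $-2,-1,0,2,3,4$. Only degree zero is compatible with the bound, so the limit is $a(1-2t^2/r^2)=a\cos2\vartheta$ for some $a\in\R$. For this function $A=-2\pi a$.

Choose first $r_\eps$ where $K_\eps$ is nearly attained. Then $a\ne0$, so $\sup|A|/\omega_\eps\gtrsim K_\eps$ along a subsequence. This last supremum is attained, since $A(\infty)=0$. Now let $r_\eps$ be its maximizer. Again $r_\eps\to\infty$ and $a\neq0$. By \eqref{resonance}, both $A(r_\eps)$ and $A'(r_\eps)$ have the sign of $-a$. So $|A|/\omega_\eps$ is strictly increasing at its maximizer, which is absurd. Thus $K_\eps$ is bounded, and \eqref{nonrad} gives the bound on $\partial z$.

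\emph{Step 2: $|z_t|\leq|\ell|r^{-2}$, where $\ell=\lim_{r\to\infty}r^2z_t$.} The function $\Phi=\sqrt r\,z_t$ is non-radiative, is $O(r^{-5/4})$ on $\Gamma$, and satisfies
\[
\Phi=\mathcal V\big((\tfrac{15}4-6S(z))r^{-2}\Phi\big)=\mathcal T\Phi+H,\qquad H=-6\mathcal V\big(S(z)r^{-2}\Phi\big).
\]
On $\Gamma$ we have $H=O(r^{-2})$, so $\sum_{j\geq0}\mathcal T^jH=O(r^{-2})$ by \eqref{eigen}. The difference between $\Phi$ and this sum is fixed by $\mathcal T$ and is $O(r^{-5/4})$. By Lemma \ref{poly} it is static. Hence
\begin{equation}\label{expansion}
\Phi=\ell r^{-3/2}+\sum_{j\geq0}\mathcal T^jH=\ell r^{-3/2}+O(r^{-2}).
\end{equation}
The same argument applies after a time translation. So \eqref{expansion} holds on every outward cone, with the same $\ell$. Since $0\leq S\leq1$, we have $|\frac{15}4-6S|\leq\frac{15}4$. Therefore
\[
|\Phi|\leq\mathcal T^j|\Phi|\leq|\ell|r^{-3/2}+C(5/8)^jr^{-2}
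\]
on such a cone. Let $j\to\infty$.

\emph{Step 3: $\ell=0$.} Let $t\geq2$ and $r\geq1$. On the outward cone of $(t,r)$, Steps 1 and 2 give $|z(t',r')|\lesssim r'^{-3/4}+t/r'^2$. Inserting this in \eqref{expansion} yields $|r^2z_t-\ell|\lesssim|\ell|(r^{-3/4}+t/r^2)$. If $\ell\neq0$, it follows that $\int_0^\infty z_t^2\,r\,dr\gtrsim1/t$. The virial identity
\begin{equation}\label{virial}
\partial_t(r^2z_tz_r)=\tfrac12\partial_r\big(r^2z_t^2+r^2z_r^2-S(z)^2\big)-rz_t^2
\end{equation}
then shows that $J(t)=-\int_0^\infty r^2z_tz_r\,dr$ satisfies $J(t)-J(2)\gtrsim\log(t/2)$. Here cutoff errors at $r=0$ and $r=\infty$ vanish because the energy is finite. On the other hand, splitting the integral at $r=1$ and $r=t$ gives
\[
|J(t)|\lesssim1+\int_1^t|z_r|\,dr+\int_t^\infty r^{-7/4}dr\lesssim\sqrt{\log t}.
\]
So $\ell=0$, and $z_t=0$ by Step 2.
\end{proof}

\section{Concentration in dimension four}\label{sec:four}
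In this section $d=4$. We treat two settings together.
\begin{itemize}
\item[(A)] $(\psi_n)$ is quiet and $\la_0=1$. A sequence of times is \emph{relevant} if it is bounded.
\item[(B)] $\psi_n=\psi$ is one admissible solution with $T=T_+<\infty$, and $\la_0=T-t$. A sequence of times $t_n<T$ is \emph{relevant} if $t_n\to T$.
\end{itemize}
We drop the index $n$ from functions. The expressions $o(1)$, $O(1)$ and ``eventually'' refer to all relevant sequences.

\subsection{Decomposition into instantons}
Let $\tilde h=(r^2/3+\sin^2y)^{1/2}$, $z=Y/\sqrt{3r}=\int_0^\psi\tilde h\,dy$ and $\Delta=\partial_r^2+r^{-1}\partial_r$. By \eqref{FY},
\begin{equation}\label{zeq}
z_{tt}-\Delta z+\frac{f(r,z)}{r^2}=0,\qquad f=4z-\int_0^\psi\big(6-\theta(1-\theta)\big)\tilde h\sin^2y\,dy .
\end{equation}
Let $\psi$ be bounded and $r\leq\frac12$. We have $(1-\theta)\sin^2y\leq r^2/3$, and
\[
0\leq\tilde h-|\sin y|\leq r\tilde h_r=(1-\theta)\tilde h=\frac{r^2}{3\tilde h},\qquad\int_0^\pi\frac{dy}{\tilde h}\lesssim\log\frac1r .
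\]
It follows that $z-z_0(\psi)=O(r^2\log\frac1r)$ and
\begin{equation}\label{fdiff}
|f_z-f_0'|+r|f_r|\lesssim r^2\log\tfrac1r,\qquad|f-f_0|\lesssim|z|\,r^2\log\tfrac1r .
\end{equation}
For $z$ in a compact subset of $(0,2)$ we have more precisely $z-z_0(\psi)=\frac16r^2\log\frac1r+O(r^2)$. The integral in \eqref{zeq} equals $6\int_0^{z_0(\psi)}S+O(r^2)$, so for such $z$
\begin{equation}\label{fcore}
f-f_0=S(z)\,r^2\log\tfrac1r+O(r^2).
\end{equation}
The same bounds show that the energy in $\rho'<r<\rho\leq\frac12$ is $\frac32\int_{\rho'}^\rho\mathfrak e\,r\,dr+O(\rho)$.

Integrate $\Lb LY=O(r^{-3/2})$ and then $\Lb L^2Y=O(r^{-5/2})$ inward from $r=\frac12$, using (Q2) or Lemma \ref{getquiet}(1). This gives
\begin{equation}\label{apriori}
|z|+r|Lz|+r^2|L^2z|\lesssim1\quad\text{for }r\leq\tfrac12 .
\end{equation}
All of this remains true when $\psi$ is replaced by $\pm(\psi-l\pi)$ with $l$ bounded.

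In setting (B), the local energy inequality shows that the energy in $r>T-t$ at time $t$ is at most $E^*$. Since $\psi$ is smooth up to time $T$ for $r>0$, we conclude that
\begin{equation}\label{exterior}
\text{the energy in }r<T-t\text{ tends to }E-E^*,\qquad\lim_{\rho\to0}\limsup_{t\uparrow T}\int_{T-t}^\rho\mathfrak e\,r\,dr=0 .
\end{equation}
As $E^*$ is finite, $\psi(T,0^+)\in\pi\Z$. In this section we subtract this constant from $\psi$. Then $\Lb Y(T,\cdot)\in L^2(0,\frac12)$.

\begin{lemma}\label{limits}
Let $(t_n)$ be relevant, $r_n\to0$ and $r_n\lesssim\la_0(t_n)$. A subsequence of $z(t_n+r_nt,r_nr)$ converges locally uniformly to $2l$ or to $2l\pm Q_\la$, for some $l\in\Z$ and $\la>0$. At $t=0$ the first derivatives converge in $L^2_{\rm loc}(0,\infty)$. If $r_n\simeq\la_0(t_n)$, the limit is $0$.
\end{lemma}
\begin{proof}
For small $r$ we have $|LY|\lesssim r^{-1/2}$ and $|\Lb Y|\leq\mathcal R(t-r)+Cr^{-1/2}$. Here $\mathcal R=\mathcal R_n^+$ in (A) and $\mathcal R(u)=|\Lb Y(T,T-u)|$ in (B). In both cases the $L^2$ norm of $\mathcal R$ within distance $O(r_n)$ of $t_n$ tends to zero. So a subsequence converges locally uniformly to a solution of \eqref{strong} with bounded energy and $|\partial z|\lesssim1/r$. In the rescaled form of \eqref{transport} the integrals converge, and the boundary terms are $o(1)+O(s^{-1/2})$ in $L^2_{\rm loc}$. This gives convergence of the derivatives. When $r_n\simeq T-t_n$, we stop the outgoing ray at time $T$, where the boundary term is $o(1)$.

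If $r_n/\la_0(t_n)\to0$, the limit exists for all times and Proposition \ref{rigid2} applies. Otherwise we are in (B). After a translation the limit is defined for $t<0$, and it vanishes for $t+r\geq0$ by \eqref{exterior}. Fix $\delta>0$ and let $m(v)=\sup\{|z|:t+r=v,\ r\geq\delta\}$. Integrating from infinity gives $|L(\sqrt r\,z)|\lesssim r^{-1/2}m(t+r)$ for $r\geq\delta$. Hence $m(v)\lesssim\delta^{-1}\int_v^0m$, and $m=0$.
\end{proof}

Fix $0\leq\chi\in C_c^\infty(\frac12,2)$ with $\chi(1/r)=\chi(r)$ and $\int\chi\,\frac{dr}r=1$. Let $\bar z(t,\la)=\int z(t,r)\chi(r/\la)\frac{dr}r$.

\begin{lemma}\label{scales}
After passing to a subsequence in \textup{(A)}, there are $N\geq0$, signs $\iota_j$ and smooth functions $\la_1>\dots>\la_N>0$, eventually defined, such that
\[
\la_j/\la_{j-1}+|\la_j'|+\la_j|\la_j''|=o(1),\qquad1\leq j\leq N .
\]
The limit in Lemma \ref{limits} is an even integer plus $\iota_jQ$ if $r_n=\la_j(t_n)$. It is constant if $|\log(r_n/\la_j(t_n))|\to\infty$ for all $j\geq1$.
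\end{lemma}
\begin{proof}
Consider the set of $\la\in(0,\la_0]$ for which $\bar z(t,\la)$ is an odd integer. Since $Q(r)+Q(1/r)=2$, the static solution $2l\pm Q$ has exactly one such point, namely $\la=1$, and $\partial_\la\bar z\neq0$ there. A constant $2l$ has none. In Lemma \ref{limits} the rescaled $\bar z$ converges in $C^2$, because \eqref{zeq} expresses $\partial_t^2\bar z$ through integrals of $z$ and $f(r,z)$.

By Lemma \ref{limits} and Corollary \ref{away}, all points of the set are therefore $o(\la_0)$, nondegenerate, and separated from each other by diverging ratios. Each carries energy at least $4-o(1)$, so their number is bounded. None can enter from $\la=0$, because each solution is smooth. The implicit function theorem gives the functions $\la_j$, and their derivative bounds follow since the limits are static. Finally, any nonconstant limit produces a point of the set at a comparable scale.
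\end{proof}

\subsection{Modulation estimates}
Fix $j\geq1$ in (A), or $j\geq2$ in (B), and assume that
\begin{equation}\label{inner}
j=N,\quad\text{or eventually }\la_{j+1}\leq\la_j^9 .
\end{equation}
Write $\la=\la_j$, $\La=\la_{j-1}$, $\mu=\la/\La$ and $d\tau=dt/\La$. Note that $\La'=o(1)$. Times within bounded $\tau$-distance of a relevant sequence are again relevant.

Replace $\psi$ by $\pm(\psi-l\pi)$ so that the limit at scale $\la$ is $Q$. Changing $\la$ by a factor $1+o(1)$, we can keep the condition $\bar z(t,\la)=1$ and the bounds of Lemma \ref{scales}. Then $g=z-Q_\la$ satisfies
\begin{equation}\label{orth}
\int g\,\chi(r/\la)\,\frac{dr}r=0 .
\end{equation}
Let $Z=r^2/(\la^2+r^2)^2$. Then
\begin{equation}\label{Z}
\partial_tQ_\la=4\la\la'Z,\qquad\Delta Z=\frac{f_0'(Q_\la)}{r^2}Z,\qquad\int_0^\infty Z^2r\,dr=\frac1{6\la^2}.
\end{equation}
Fix $\sigma=\frac54$ and define
\[
w=\Big(\frac{\la+r}{\La+r}\Big)^\sigma+\Big(\frac{\la^9}r\Big)^{1/4},\qquad M(t)=\sup_{0<r\leq1/2}\frac{|g|}w+\frac{\la'^2+\la|\la''|}{\mu^\sigma}.
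\]
The second term of $w$ absorbs the inner instantons. For $r\gtrsim\la$ it is dominated by the first. Distinguishing $s\leq\la(t)$ from $s\geq\la(t)$, and using $|\la'|,|\La'|\leq1$, we find
\begin{equation}\label{tempered}
w(t\pm s,r+s)\lesssim(1+s/r)^\sigma w(t,r).
\end{equation}

\begin{proposition}\label{modulation}
We have $M=O(1)$, and eventually $|g|+r|Lg|\lesssim w$ for $r\leq\frac12$.
\end{proposition}
\begin{proof}
\emph{Step 1: derivatives.} Let $(t_n)$ be relevant, $K\geq1$ and $\delta=\frac12\La(t_n)K^{-1/4}$. Suppose that $M\leq2K$ for $|t-t_n|\leq\delta$. We claim that, uniformly in $K$,
\begin{equation}\label{deriv}
|g|+r|Lg|+r^2|L^2g|\lesssim Kw\quad\text{for }|t-t_n|\leq\delta/2,\ r\leq\tfrac12 .
\end{equation}
By \eqref{apriori} and Lemma \ref{scales} the left side is $O(1)$. This suffices for $r\geq\delta/8$, where $Kw\gtrsim1$. The function $X=\sqrt r\,g$ solves
\begin{equation}\label{Xeq}
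\Lb LX=-\mathcal F-H,\qquad\mathcal F=r^{-3/2}\big(f(r,z)-f_0(Q_\la)-\tfrac14g\big),\qquad H=\sqrt r\,\partial_t^2Q_\la .
\end{equation}
Since $L=\Lb+2\partial_r$, we also have $\Lb(L^2X+H)=-L\mathcal F-2H_r$, which does not involve $\la'''$. By \eqref{fdiff} and the Lipschitz continuity of $f_0'$,
\[
|\mathcal F|+|H|+r|H_r|\lesssim r^{-3/2}Kw,\qquad|L\mathcal F|\lesssim r^{-5/2}(Kw+r|Lg|).
\]
Let $\Omega=\{0<r\leq\delta/4,\ |t-t_n|\leq\delta/2+r\}$ and $N_i=\sup_\Omega r^{i-1/2}|L^iX|/w<\infty$. Integrate along incoming rays from $r=\delta/4$, using \eqref{tempered} and $\sigma<\frac32$. This gives $N_2\lesssim K+N_1$. Taylor's formula on outgoing segments of length $\eps r$ gives $N_1\lesssim\eps N_2+K/\eps$. Taking $\eps$ small proves \eqref{deriv}.

It remains to bound $M$. Suppose this fails. Lemma \ref{doubling}, in the variable $\tau$, gives a relevant sequence with $K=M(t_n)\to\infty$ and $M\leq2K$ for $|t-t_n|\leq\delta$. Since $M\lesssim\mu^{-\sigma}$, we have $\la(t_n)\lesssim\La(t_n)K^{-4/5}$. So $\la=o(\delta)$ on this whole interval.

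\emph{Step 2: rescaled limits.} Let $|s_n-t_n|\leq\delta/4$ and $\la(s_n)^9\ll r_n\ll\delta$. Set
\[
X_n(t,r)=\frac{X(s_n+r_nt,r_nr)}{Kw(s_n,r_n)\sqrt{r_n}} .
\]
On bounded sets we have, for large $n$, $w(s_n+r_nt,r_nr)\lesssim(r^{-1/4}+r^\sigma)w(s_n,r_n)$. The constant does not depend on the set, because $\la',\La'=o(1)$. By \eqref{deriv} and Lemma \ref{compact}, a subsequence converges to a function $X_\infty$ with
\[
|X_\infty|+r|LX_\infty|+r^2|L^2X_\infty|\lesssim r^{1/4}+r^{7/4}\quad\text{on }\R\times(0,\infty).
\]

Suppose first that $r_n/\la(s_n)$ tends to $0$ or $\infty$. By \eqref{inner} and Lemma \ref{scales}, $z$ and $Q_\la$ converge at scale $r_n$ to the same even integer. The contributions of $H$ and of $f-f_0$ to \eqref{Xeq} vanish in the limit. So $X_\infty$ solves the equation of Lemma \ref{linear} with $\nu=2$, $b=0$, and $X_\infty=0$.

Now let $r_n=\la(s_n)$. Here $w(s_n,r_n)\simeq\mu_n^\sigma$ with $\mu_n=\mu(s_n)$, and we normalize by $\mu_n^\sigma$ instead. In rescaled time, $\la\la''/(K\mu_n^\sigma)$ converges weak-$*$ to a bounded function $a(t)$. Also $\la'^2/(K\mu_n^\sigma)$ converges to a constant $B$, since its derivative is $O(|\la'|)$. Put $Z_*=\sqrt r\,Z$ and $H_*=4\sqrt r(Z+\la\partial_\la Z)$, both at $\la=1$. Then
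\begin{equation}\label{limiteq}
(\partial_t^2-\partial_r^2+U)X_\infty=-4a(t)Z_*-BH_*,\qquad U=\frac{15}{4r^2}-\frac{24}{(1+r^2)^2}.
\end{equation}
By \eqref{Z}, $Z_*''=UZ_*$ and $\int H_*Z_*\,dr=0$. By \eqref{orth}, $\int X_\infty\chi\,r^{-3/2}dr=0$ for all $t$.

Let $\eta\in C_c^\infty(\R\setminus\{0\})$ and $A=-4D^{-2}\eta(D)a$. Then $\eta(D)X_\infty+AZ_*$ satisfies the hypotheses of Lemma \ref{linear}. Its spectrum avoids $0$, so it vanishes. The orthogonality condition gives $A=0$, and hence $\eta(D)X_\infty=0$. Thus $a$ and $X_\infty$ are independent of $t$. Testing \eqref{limiteq} against $Z_*$ gives $a=0$; the boundary terms vanish by the bounds on $X_\infty$. Since $s_n$ was arbitrary, we have shown that
\begin{equation}\label{inertia}
\sup_{|t-s|\leq\la(s)}|\la'(t)-\la'(s)|=o\big(K\mu(s)^\sigma\big)\quad\text{uniformly for }|s-t_n|\leq\delta/4 .
\end{equation}
Moreover, if $B=0$, then $X_\infty$ is a multiple of $Z_*$, and so $X_\infty=0$ by orthogonality.

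\emph{Step 3: the velocity.} From now on $s_n=t_n$ and $\la_n=\la(t_n)$. We claim that $b_n:=|\la'(t_n)|$ satisfies $b_n^2=o(K\mu_n^\sigma)$. Otherwise $b_n^2\simeq K\mu_n^\sigma$ along a subsequence, and $\la_n/b_n\lesssim\La(t_n)K^{-1/2}=o(\delta)$. Fix a small $\eps>0$. Move from $t_n$ for a time at most $\la_n/b_n$, in the direction in which $\la$ decreases. As long as $\eps\la_n\leq\la\leq2\la_n$, applying \eqref{inertia} $O(1/(\eps b_n))$ times gives $\la'-\la'(t_n)=o(b_n)$. So $\la$ reaches $\eps\la_n$. At that moment $M\leq2K$ yields $b_n^2\lesssim\eps^\sigma K\mu_n^\sigma$, which is false for small $\eps$.

\emph{Step 4: conclusion.} By Step 3 we have $B=0$. Hence $X_\infty=0$ at every scale allowed in Step 2. Differentiate \eqref{orth} twice in $t$, insert the equation and $g_t=Lg-g_r$, and integrate by parts. At $t=t_n$ we get
\[
\la|\la''|\lesssim\la'^2+\sup_{\la/2\leq r\leq2\la}\big(|g|+|\la'|\,r|Lg|\big)+\la^2\log\tfrac1\la=o(K\mu_n^\sigma).
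\]
As $M(t_n)=K$, there must be $r_n$ with $|g(t_n,r_n)|\geq\frac12Kw(t_n,r_n)$. Then $w(t_n,r_n)\lesssim1/K$, which forces $\la_n^9\ll r_n\ll\delta$. The corresponding limit $X_\infty$ is nonzero, a contradiction.
\end{proof}

\subsection{The law of motion}
At scale $\La$, the function $z$ converges to $\iota(2-Q)$. Here $\iota=-\iota_j\iota_{j-1}$ if $j\geq2$, and $\iota=0$ if $j=1$, by Corollary \ref{away}.

\begin{lemma}\label{riccati}
For each small $\eps>0$ there is a function $b$ such that eventually
\begin{equation}\label{law}
\begin{split}
(\log\la)_\tau&=b+O(\eps^{1/4})(1+|b|),\\
b_\tau&=-b^2+12\iota-\big(1+O(\eps)\big)\La^2\log\tfrac1\la+O(\eps^{1/4})(1+b^2),
\end{split}
\end{equation}
with constants independent of $\eps$.
\end{lemma}
\begin{proof}
Fix a smooth $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\xi=\chi_0\Big(\frac r{\eps\La}\Big),\qquad x=\frac{\la'}\la,\qquad P=\int z_tZ\xi\,r\,dr,\qquad b=\tfrac32\La P .
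\]
Direct integration gives, eventually,
\begin{equation}\label{wint}
\int_0^{2\eps\La}wZ\,dr\lesssim\frac{\eps^{1/4}}\La,\qquad\int_0^{2\eps\La}w^2Z\,\frac{dr}r\lesssim\frac{\eps^{1/2}}{\La^2}.
\end{equation}
Let $\Phi$ be supported in $r\leq2\eps\La$, with $|\Phi|+r|\Phi_r|\lesssim Z$. Write $g_t=Lg-g_r$ and integrate by parts. Proposition \ref{modulation} then gives $|\int g_t\Phi\,r\,dr|\lesssim\eps^{1/4}/\La$. Together with \eqref{Z}, this yields
\[
P=\tfrac23x+O(\eps^{1/4})(|x|+\La^{-1}),\qquad\int z_t\,\partial_t(Z\xi)\,r\,dr=-\tfrac23x^2+O(\eps^{1/4})(x^2+\La^{-2}).
\]
The remaining part of $P'$ is, by \eqref{zeq} and \eqref{Z},
\[
\int z_{tt}Z\xi\,r\,dr=\int g\,(Z\Delta\xi+2Z_r\xi_r)\,r\,dr-\int(f-f_0)Z\xi\,\frac{dr}r+O\Big(\int_0^{2\eps\La}g^2Z\,\frac{dr}r\Big).
\]
The last term is controlled by \eqref{wint}.

The first integral is supported where $r\simeq\eps\La$. There $Z\sim r^{-2}$, $Z_r\sim-2r^{-3}$, and $g=(2\iota+O(\eps^2))r^2/\La^2$. Since $\int(r\Delta\xi-4\xi_r)\,dr=4$, this integral is $(8\iota+O(\eps^2))/\La^2$.

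In the second integral use \eqref{fcore} on $\eps\la\leq r\leq\la/\eps$. Elsewhere use \eqref{fdiff}, with $|z|\lesssim1$ for $r\leq\eps\la$ and $|z|\lesssim\la^2/r^2+(r/\La)^\sigma$ for $r\geq\la/\eps$. We obtain
\[
\int(f-f_0)Z\xi\,\frac{dr}r=\Big(\int_0^\infty\frac{4y^5\,dy}{(1+y^2)^4}+O(\eps)\Big)\log\frac1\la=\Big(\frac23+O(\eps)\Big)\log\frac1\la .
\]
Now \eqref{law} follows from $b_\tau=\frac32\La^2P'+\La'b$.
\end{proof}

\begin{proposition}\label{tower}
In both settings, for $2\leq j\leq N$ we have $\iota_j=-\iota_{j-1}$, and eventually $\la_j\leq\la_{j-1}^A$ for each $A\geq1$. In setting \textup{(A)}, $N=0$. Consequently a quiet sequence tends to zero uniformly in $r\geq0$ on bounded time intervals.
\end{proposition}
\begin{proof}
We use downward induction on $j$, so that \eqref{inner} holds. Fix $\eps$ small. If $\iota=-1$, then \eqref{law} gives $b_\tau\leq-\frac12(1+b^2)$. The same holds for $j=1$ in (A), where $\La=1$ and $\la=o(1)$. This inequality cannot hold on a $\tau$-interval of length $2\pi$. So both cases are impossible.

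Let $j\geq2$ and $\iota=1$. Suppose that $\la(t_n)>\La(t_n)^A$ along a relevant sequence. Put $\ell_n=\log(1/\La(t_n))\to\infty$ and normalize $\tau(t_n)=0$. Since $(\log\La)_\tau=\La'=o(1)$, for $|\tau|\leq3A\ell_n$ we have $\La\leq e^{-\ell_n/2}$ and $t-t_n=o(1)$. These times are relevant; in (B) note that $\tau\to\infty$ as $t\uparrow T$.

The relations \eqref{law} are invariant under $(\tau,b)\mapsto(-\tau,-b)$, so we may assume that $b\geq0$ at $\tau=0$. As long as $\log\la\geq-A\ell_n-2$, we have $\La^2\log\frac1\la=o(1)$. Then $b_\tau\geq1$ whenever $|b|\leq2$, so $b\geq\min(\tau,1)$. By continuity,
\[
\log\la\geq-A\ell_n-1+\tfrac12(\tau-1)\quad\text{for }0\leq\tau\leq3A\ell_n .
\]
This gives $\la>1$ at the endpoint, which is absurd. The induction is complete, and in (A) it excludes $N\geq1$.

Thus in (A) all limits in Lemma \ref{limits} are even integers. By continuity in $r$ and Corollary \ref{away} they are all zero, which gives the last claim.
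\end{proof}

\subsection{Proof of Theorem \ref{resolution}}
We work in setting (B). The uniform decomposition follows from Lemma \ref{scales} and \eqref{exterior}, and the last assertion is contained in Proposition \ref{tower}.

For the energy identity we combine the virial multiplier with the multiplier $f_0(z)$, as in \cite{JK17}. Let
\[
I(t)=-\int z_t\big(5rz_r+f_0(z)\big)\chi_0\Big(\frac r{T-t}\Big)r\,dr .
\]
By Lemma \ref{limits}, the energy in $\delta(T-t)<r<2(T-t)$ tends to zero for each $\delta>0$. Hence $I=o(T-t)$. By \eqref{virial}, \eqref{zeq} and \eqref{fdiff},
\[
I'=\int_0^{T-t}\Big(\big(5-f_0'(z)\big)z_t^2+f_0'(z)z_r^2+\frac{f_0(z)^2}{r^2}\Big)r\,dr+o(1).
\]
The integral over $\la_j/R<r<R\la_j$ converges to $[rQ_rf_0(Q)]_{1/R}^R$, which is small for large $R$. Outside these intervals $z$ is close to $2\Z$, so the integrand is at least $\mathfrak e$. By \eqref{exterior},
\[
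\liminf_{t\uparrow T}I'\geq\tfrac23(E-E^*-4N)\geq0 .
\]
As $I=o(T-t)$, we conclude that $E-E^*=4N$. So no energy remains in $r<T-t$ outside the instantons, where $\operatorname{dist}(z,2\Z)\leq S(z)$. Now \eqref{norm} follows from Lemma \ref{limits}, from \eqref{exterior}, and from continuity in the energy norm on $r\geq\rho>0$.

It remains to show that $N\geq1$. Suppose $N=0$. For $t_0$ near $T$, multiply the Cauchy data of $\zeta=\sqrt3\,z/r^2$ by $\chi_0(r/(2(T-t_0)))$. The result is smooth and small in $\dot H^1\times L^2(\R^6)$. Denote again by $\zeta$ the corresponding solution of \eqref{zeta} for $t\leq T$. It is supported in $r\leq1$. There $|\mathcal G_\zeta|\lesssim|\zeta|$, and $\mathcal G_{\zeta\zeta}$ and $\mathcal G_{\zeta\zeta\zeta}$ are bounded. We use the Strichartz estimate on $\R^{1+6}$ \cite{KT98},
\[
\|u\|_{L^2L^4}+\|\partial u\|_{L^\infty L^2}\lesssim\|\partial u(t_0)\|_{L^2}+\|\Box u\|_{L^1L^2}.
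\]
It shows that $\zeta$ is small in $L^2L^4\cap L^\infty L^3$, and then bounds the left side for $u=\zeta_t$ and $u=\zeta_{tt}$. By the equation, the smallness in $L^3$, and $\dot H^2\subset L^6$, the functions $\zeta$ and $\zeta_t$ are bounded in $L^\infty L^6$. This allows $u=\zeta_{ttt}$, and in the same way gives $\zeta_{tt}\in L^\infty L^6$. Elliptic estimates now bound $\zeta$ in $W^{2,3}\subset L^{12}$, and then in $W^{2,6}\subset L^\infty$. So $\zeta$ is smooth up to time $T$. By finite speed of propagation the same is true of $\psi$ near the origin, a contradiction.\qed

\section{Regularity at the origin}\label{sec:origin}
Let $d\geq4$ and let $(\psi_n)$ be quiet. If $d=4$, then $\psi_n\to0$ uniformly on bounded time intervals by Proposition \ref{tower}, so the degree is eventually zero. In all cases, each $Y_n$ with $n$ large is therefore $O(r)$ at the origin, locally uniformly in $t$.

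\subsection{Triviality of rescaled limits}
For bounded $t_n$, $r_n\to0$ and $A_n>0$, set
\begin{equation}\label{rescale}
\phi_n(t,r)=A_n^{-1}Y_n(t_n+r_nt,r_nr).
\end{equation}
This solves \eqref{Yeq} with $F_n(r,\phi)=r_n^2A_n^{-1}F(r_nr,A_n\phi)$, and $|F_n|\lesssim|\phi|/r^2$.

\begin{proposition}\label{trivial}
Let $\frac12<\alpha<1$. Suppose there is $C$ such that, on each bounded set, $|\phi_n|+r|L\phi_n|\leq Cr^\alpha$ for large $n$. Then $\phi_n\to0$ locally uniformly.
\end{proposition}
\begin{proof}
By Lemma \ref{compact} we may assume that $\phi_n\to\phi$, and that $A_n/r_n^p\to\kappa\in[0,\infty]$.

If $d=4$ or $\kappa=0$, the rescaled $\psi_n$ tend to zero, so $F_n(r,\phi_n)\to c_d\phi/r^2$. Let $d\geq5$ and $\kappa=\infty$. We have $q(1)=3(d-2)$, and the mean of $\sin^2y$ with respect to $|\sin y|\,dy$ is $\frac23$. Averaging \eqref{FY} over periods gives $F_n(r,\phi_n)\to(c_d-2(d-2))\phi/r^2$. In these cases Lemma \ref{linear} applies, with $\nu=\frac d2$ and $\nu=\frac{d-4}2$ respectively, and $\phi=0$.

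It remains to treat $d\geq5$ and $0<\kappa<\infty$. We may take $A_n=r_n^p$. Then $F_n\to F^0$ locally uniformly, where
\[
r^2F^0_\phi=c_d-3(d-2)S(z),\qquad z=\frac\phi{\sqrt{d-1}\,r^p},
\]
and $z$ solves \eqref{strong}. Since $\alpha<1\leq p$, we have $z\to0$ as $r\to\infty$. By \eqref{transport}, $L\phi_n\to L\phi$ pointwise, and
\begin{equation}\label{noincoming}
L\phi(t,r)=-\int_0^\infty F^0|_{(t-s,r+s)}\,ds .
\end{equation}

\emph{Step 1: $|\phi|+r|L\phi|\lesssim\min(r^\alpha,r^{1/4})$.} Suppose that $\sup|\phi|/(r^{1/4}+\eps r^\alpha)\to\infty$ as $\eps\to0$. Points where the supremum is nearly attained have $r\to\infty$. Rescale at these points as in Proposition \ref{rigid1}. By \eqref{noincoming} and Lemma \ref{compact}, we obtain a nonzero solution $\tilde\phi$ of the linear equation with $\nu=\frac d2$, such that $|\tilde\phi|+r|L\tilde\phi|\lesssim r^{1/4}+r^\alpha$. This contradicts Lemma \ref{linear}. The bound on $L\phi$ follows from \eqref{noincoming}.

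\emph{Step 2: a non-radiative solution with this bound is zero.} It is static by Proposition \ref{rigid1}. By \eqref{strong},
\[
\frac d{dr}\Big[r^{d-4}\Big(r^2z_r^2-\frac{d-2}2S(z)^2\Big)\Big]=-(d-4)r^{d-5}\Big(r^2z_r^2+\frac{d-2}2S(z)^2\Big).
\]
The bracket is $O(\phi^2/r+r\phi_r^2)$, which vanishes at both ends. Hence $z$ is constant, and so $z=0$.

\emph{Step 3: $\phi$ is non-radiative.} Let $W_n=\int_0^\phi F_n$ and define
\[
\mathcal E_n(u,v)=\int_0^{(v-u)/2}\Big(\tfrac12(L\phi_n)^2+W_n\Big)(u+r,r)\,dr .
\]
We have $\Lb(\frac12(L\phi_n)^2+W_n)+L(\frac12(\Lb\phi_n)^2+W_n)=0$. The flux $\partial_t\phi_n\partial_r\phi_n$ vanishes at $r=0$ since $\psi_n$ is smooth. So for $u_1<u_2<v$,
\[
\mathcal E_n(u_1,v)-\mathcal E_n(u_2,v)=\int_{(v-u_2)/2}^{(v-u_1)/2}\Big(\tfrac12(\Lb\phi_n)^2+W_n\Big)(v-r,r)\,dr .
\]
Since $\alpha>\frac12$, the left side converges by dominated convergence. By weak lower semicontinuity, $\phi$ satisfies the same relation with $\geq$ in place of equality.

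By Step 1, $\mathcal E(u)=\mathcal E(u,\infty)$ is bounded, and $\Lb\phi=\mathcal R(t-r)+O(r^{-3/4})$ for some $\mathcal R\in L^2_{\rm loc}$. Letting $v\to\infty$ gives
\begin{equation}\label{flux}
\frac14\int_{u_1}^{u_2}\mathcal R^2\,du\leq\mathcal E(u_1)-\mathcal E(u_2).
\end{equation}
Thus $\mathcal R\in L^2(\R)$. The time translates of $\phi$ are precompact by Lemma \ref{compact}. Their limits as $t\to\pm\infty$ are non-radiative, hence zero by Step 2. By \eqref{noincoming} and dominated convergence, $\mathcal E(\pm\infty)=0$. Now \eqref{flux} gives $\mathcal R=0$, and Step 2 gives $\phi=0$.
\end{proof}

\begin{corollary}\label{holder}
For $\frac12<\alpha<1$, $M_n(t):=\sup_{0<r\leq1}r^{-\alpha}|Y_n(t,r)|\to0$ locally uniformly in $t$.
\end{corollary}
\begin{proof}
By Corollary \ref{away}, it suffices to prove local uniform boundedness for every such $\alpha$. If this fails, Lemma \ref{doubling} gives bounded $t_n$ with $K=M_n(t_n)\to\infty$ and $M_n\leq2K$ for $|t-t_n|\leq\delta=K^{-1/4}$. By Lemma \ref{energybound}, $|Y_n|\lesssim Kr^\alpha$ also holds for $r\geq\delta/2$, at all times. Then \eqref{transport} and (Q2) give $r|LY_n|\lesssim Kr^\alpha$ for $|t-t_n|\leq\delta/2$ and $r\leq1$.

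The supremum $M_n(t_n)$ is attained at some $r_n$, and $r_n\lesssim K^{-2}=o(\delta)$ by Lemma \ref{energybound}. With $A_n=Kr_n^\alpha$ we have $|\phi_n(0,1)|=1$, which contradicts Proposition \ref{trivial}.
\end{proof}

\subsection{Proof of Theorem \ref{quiet}}
Let $\alpha=\frac34$, $\alpha'=\frac{d+1}2-\gamma$ and $\beta=\alpha'-\alpha$, where $\gamma\in(0,\frac12]$ is chosen as follows. Each derivative of $\mathcal G$ in \eqref{zeta} grows at most polynomially in $\zeta$, uniformly for $r\leq1$. Moreover,
\[
F=c_dr^{-2}Y-r^{(d+1)/2}\,\mathcal G\big(r,r^{-(d+1)/2}Y\big).
\]
If $|Y|\leq2r^{\alpha'}$, then $|\zeta|\leq2r^{-\gamma}$. Compared with the first term, the second gains $r^2$ and loses $r^{-O(\gamma)}$. So for small $\gamma$,
\begin{equation}\label{symbol}
|\partial_r^i\partial_Y^jF|\lesssim r^{\alpha'-2-i-j\alpha'}\quad\text{if }i+j\leq d,\ |Y|\leq2r^{\alpha'},\ r\leq1 .
\end{equation}
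Let $\rho_n(t)$ be the least $\rho\geq0$ such that
\[
|Y_n(t,r)|\leq r^{\alpha'}+\rho^\beta r^\alpha\quad\text{for }0<r\leq1 .
\]
It is continuous in $t$, and tends to zero locally uniformly by Corollary \ref{holder}. We claim that $\rho_n(0)=0$ for large $n$. This implies the theorem. Indeed, it gives $|\psi_n(0,r)|\leq r^{-p-1}|Y_n|\leq r^{1-\gamma}$ on $(0,1]$, and uniform convergence then follows from Corollary \ref{away} and Lemma \ref{energybound}.

\emph{Step 1: choice of time.} Suppose that $\rho_n(0)>0$ along a subsequence. Let $\eps_n=(\max_{|t|\leq10}\rho_n)^{1/2}\to0$, and let $t_n$ maximize $\rho_n(t)-\eps_n|t|$ on $[-10,10]$. Then $|t_n|\leq\eps_n$, $\varrho_n:=\rho_n(t_n)>0$, and
\[
\rho_n(t)\leq\tilde\rho_n(t):=\varrho_n+\eps_n|t-t_n|\quad\text{for }|t|\leq10 .
\]

\emph{Step 2: derivatives.} For $|t_0-t_n|\leq1$, let $\Omega=\{\tilde\rho_n(t_0)+\frac12|t-t_0|\leq r\leq1\}$. On $\Omega$ we have $|Y_n|\leq2r^{\alpha'}$. Put $N_j=\sup_\Omega r^{j-\alpha'}|L^jY_n|<\infty$. Points with $r\geq\frac12$ are controlled by (Q2). From any other point, both outward null rays stay in $\Omega$ until $r=1$.

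The Landau--Kolmogorov inequality on outgoing segments of length $r$ gives $N_j\lesssim(1+N_d)^{j/d}$ for $j\leq d$. By the chain rule and \eqref{symbol},
\[
|\Lb L^dY_n|=|L^{d-1}[F(r,Y_n)]|\lesssim r^{\alpha'-1-d}(1+N_d)^{(d-1)/d}.
\]
Integrate inward from $r=1$, using $d>\alpha'$. We get $N_d\lesssim(1+N_d)^{(d-1)/d}$, so all $N_j$ are bounded. Hence
\begin{equation}\label{outside}
|L^jY_n|\lesssim r^{\alpha'-j}\quad\text{for }j\leq d,\ \tilde\rho_n(t)\leq r\leq1,\ |t-t_n|\leq1 .
\end{equation}
For $r<\tilde\rho_n(t)$, apply \eqref{transport} starting from radius $2\tilde\rho_n(t)$. Altogether,
\begin{equation}\label{inside}
|Y_n|+r|LY_n|\lesssim r^{\alpha'}+\tilde\rho_n(t)^\beta r^\alpha\quad\text{for }r\leq1,\ |t-t_n|\leq\tfrac12 .
\end{equation}

\emph{Step 3: rescaling.} Since $\varrho_n>0$ is minimal, there is $r_n\in(0,1]$ with
\[
A_n:=|Y_n(t_n,r_n)|=r_n^{\alpha'}+\varrho_n^\beta r_n^\alpha .
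\]
By Corollary \ref{away}, $r_n\to0$. Define $\phi_n$ by \eqref{rescale}, so that $|\phi_n(0,1)|=1$. On bounded intervals of rescaled time, $\tilde\rho_n=\varrho_n+o(r_n)$.

If $\varrho_n/r_n\to\infty$ along a subsequence, then \eqref{inside} verifies the hypothesis of Proposition \ref{trivial}, a contradiction. Otherwise $\varrho_n\lesssim r_n$ and $A_n\simeq r_n^{\alpha'}=o(r_n^p)$. By \eqref{inside} and Lemma \ref{compact}, a subsequence of $\phi_n$ converges to a nonzero solution $\phi$ of the linear equation with $\nu=\frac d2$, and $|\phi|\lesssim r^\alpha+r^{\alpha'}$. By \eqref{outside}, $|L^d\phi|\lesssim r^{\alpha'-d}$ for large $r$. Since $\alpha'<\nu+\frac12$, this contradicts Lemma \ref{linear}.\qed

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{quiet}, a quiet sequence eventually has degree zero. So part (1) follows from parts (2) and (3) of Lemma \ref{getquiet}.

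Let $T_+=\infty$. Apply Theorem \ref{quiet} to all sequences of time translates. We find that $k=0$, that $\sup_r|\psi(t,r)|\to0$, and that $|\psi|\leq r^{1/2}$ for $r\leq1$ and large $t$. With energy conservation and Hardy's inequality, this bounds $\int_0^\infty(|\partial Y|^2+Y^2/r^2)\,dr$ for large $t$.

For small $\psi$, \eqref{FY} gives $W_r=-c_d(1+O(\psi^2))Y^2/r^3$, where $W_r$ is the partial derivative at fixed $Y$. Integrating the Morawetz identity
\[
\partial_t(Y_tY_r)=\partial_r\big(\tfrac12|\partial Y|^2-W(r,Y)\big)+W_r
\]
shows that $\int_{t_0}^\infty\int_0^\infty r^{-3}Y^2\,dr\,dt<\infty$ for large $t_0$. Moreover, by Lemma \ref{energybound},
\[
|F-c_dr^{-2}Y|\lesssim\psi^2r^{-2}|Y|\lesssim(1+r)^{-1}r^{-3/2}|Y| .
\]
In other words, $(1+|x|)\,\mathcal G(|x|,\zeta)\in L^2([t_0,\infty)\times\R^{d+2})$.

Free waves on $\R^{1+(d+2)}$ satisfy the local energy decay estimate $\|(1+|x|)^{-1}\partial u\|_{L^2_{t,x}}\lesssim\|\partial u(0)\|_{L^2}$; see \cite{MS06}. By duality, the Duhamel integral for \eqref{zeta} converges in $\dot H^1\times L^2$. So $\zeta$ scatters to a radial free wave $\zeta_+$.

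The function $\phi=r\zeta_+$ solves the linear equation in the theorem. On $r\geq1$ we have $h/r^{p+1}\to1$ and $\theta\to0$ uniformly as $t\to\infty$. So there the convergence of $\zeta-\zeta_+$ gives that of $\psi-\phi$. On $r\leq1$ the local energy of $\zeta_+$, including its Hardy term, tends to zero, and hence so does that of $\zeta$. Since $r^{p+1}(|\partial\psi|+|\psi|/r)\lesssim|\partial Y|+|Y|/r$, this region contributes nothing in the limit.
\end{proof}

\end{document}
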